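\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\HH{\mathcal{H}}
\newcommand\UU{\mathcal{U}}
\newcommand\FF{\mathcal{F}}
\newcommand\sse{\subseteq}
\newcommand\Lip{\mathrm{Lip}}
\DeclareMathOperator\Diff{Diff}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\newtheorem{claim}{Claim}
\newtheorem*{claim*}{Claim}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Ergodicity and exceptional minimal sets]{Ergodicity and exceptional minimal sets of diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{circle diffeomorphism; ergodicity; exceptional minimal set; codimension one foliation; critical regularity}

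\begin{abstract}
Let $G$ be a finitely generated group of orientation preserving $C^2$ diffeomorphisms of the circle. We prove that if $G$ acts minimally, then it is ergodic for the Lebesgue measure. We also prove that if $G$ has an exceptional minimal set, then this set has measure zero and its complementary intervals fall into finitely many orbits. This confirms conjectures of Ghys, Sullivan and Hector. The corresponding statements hold for codimension one foliations of closed manifolds. We only need the derivatives to be Lipschitz, and both statements about exceptional minimal sets fail in every class $C^\alpha$ with $\alpha<2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S^1=\bR/\bZ$. For $\alpha\ge1$, the symbol $\Diff_+^\alpha(S^1)$ stands for the orientation preserving diffeomorphisms of class $C^\alpha$, a non-integer exponent being understood in the H\"older sense. Those with Lipschitz derivative form a group $\Diff_+^{1,\Lip}(S^1)$, which contains $\Diff_+^2(S^1)$.

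A group of circle homeomorphisms has a finite orbit, or acts minimally, or has an invariant Cantor set in which every orbit is dense. Such a Cantor set is called an \emph{exceptional minimal set}, and the components of its complement are its \emph{gaps}. An action by diffeomorphisms is \emph{ergodic} if every invariant measurable set has zero or full Lebesgue measure.

This paper concerns the restrictions that regularity places on a finitely generated group. Kim and Koberda \cite{KK} showed that each increase in regularity brings new algebraic restrictions. On the dynamical side, the decisive threshold has been expected to be $C^2$ since the work of Denjoy and of Sacksteder \cite{Sa}. The following question goes back to Hector, Ghys and Sullivan, and affirmative answers have been conjectured since the 1980s; see \cite{DKN09,DKN18,Na18}.

\begin{que}\label{que:main}
Let $G\le\Diff_+^2(S^1)$ be finitely generated.
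\begin{enumerate}
\item If $G$ acts minimally, is it ergodic?
\item Does an exceptional minimal set of $G$ have Lebesgue measure zero?
\item Do the gaps of such a set form finitely many $G$--orbits?
\end{enumerate}
\end{que}

For a cyclic group, part (1) is a theorem of Katok and of Herman \cite{He,KH}. Most later work follows the strategy of Sullivan (cf.\ \cite{SS}), in which small neighborhoods of a point are expanded to a definite size with bounded distortion; see Hurder \cite{Hu} and Navas \cite{Na04}. Exceptional minimal sets of Markov type were treated by Cantwell--Conlon \cite{CC} and Matsumoto \cite{Ma}, and transversely projective foliations by Inaba--Matsumoto \cite{IM}.

The obstacle to that strategy is the presence of \emph{non-expandable} points, at which every element of $G$ has derivative at most one. Deroin, Kleptsyn and Navas \cite{DKN09} answered all three parts under an additional hypothesis on such points, called property $(\star)$. For real analytic groups they then settled parts (2) and (3), and also part (1) for free groups \cite{DKN18}. The analytic case of part (1) was extended to finitely presented one-ended groups with bounded torsion by Filimonov--Kleptsyn \cite{FK}, and to groups with infinitely many ends in \cite{AFK}. To our knowledge, all three parts have remained open for $C^\infty$ groups, and part (1) for general analytic groups.

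\subsection{Summary of results}
We answer Question~\ref{que:main} affirmatively.

\begin{mainthm}
Let $G\le\Diff_+^{1,\Lip}(S^1)$ be a finitely generated group.
\begin{enumerate}
\item If $G$ acts minimally, then $G$ is ergodic.
\item If $G$ has an exceptional minimal set $K$, then $K$ has Lebesgue measure zero, and the gaps of $K$ form finitely many $G$--orbits.
\end{enumerate}
\end{mainthm}

\begin{rem}
Finite generation cannot be dropped, as infinitely generated Fuchsian groups show; see \cite{DKN09}. Part (1) is false for $C^1$ diffeomorphisms \cite{OR}.
\end{rem}

The Main Theorem is a special case of a result on pseudogroups. Let $\HH$ be a pseudogroup of local diffeomorphisms of an open set $X\sse\bR$. Following Haefliger \cite{Ha}, we say that $\HH$ is \emph{compactly generated} if some relatively compact open set $T\sse X$ meets every orbit and has the following property. The restriction of $\HH$ to $T$ is generated by finitely many maps, each of which extends to an element of $\HH$ defined near the closure of its domain. A \emph{minimal set} is a nonempty invariant set, closed in $X$, in which every orbit is dense.

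\begin{thm}\label{thm:pseudo}
Let $\HH$ be a compactly generated pseudogroup of orientation preserving diffeomorphisms with locally Lipschitz derivatives, and let $K\sse X$ be a minimal set.
\begin{enumerate}[(i)]
\item If $K=X$, then every invariant measurable set is null or conull.
\item If $K$ is nowhere dense, then $K$ is null.
\item If $K$ is nowhere dense, then the points of $K$ that are isolated from at least one side form finitely many orbits.
\end{enumerate}
\end{thm}

This gives the conjectures for foliations as well. A minimal set of a foliation is \emph{exceptional} if it is neither a compact leaf nor the whole manifold. A \emph{border leaf} of it is one that is isolated from at least one side within the minimal set.

\begin{cor}\label{cor:fol}
Let $\FF$ be a codimension one $C^2$ foliation of a closed connected manifold $Y$.
\begin{enumerate}
\item If every leaf is dense, then each saturated measurable set has zero or full volume.
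\item Each exceptional minimal set of $\FF$ has zero volume and finitely many border leaves. In particular, its complement has finitely many components.
\end{enumerate}
\end{cor}

For exceptional minimal sets, we obtain the exact critical regularity.

\begin{cor}\label{cor:crit}
For a real number $\alpha\ge1$, the following are equivalent:
\begin{enumerate}
\item $\alpha\ge2$;
\item exceptional minimal sets of finitely generated subgroups of $\Diff_+^\alpha(S^1)$ are always null;
\item such sets always have finitely many orbits of gaps.
\end{enumerate}
\end{cor}

\subsection{Notes and references}
\subsubsection{Algebraic and topological smoothing}
The groups of \cite{KK}, and the later examples of \cite{MW,EN}, cannot be made smoother even after a change of the action. The obstruction found here concerns a given action. The number of orbits of gaps is invariant under topological conjugacy. So a finitely generated group of homeomorphisms for which this number is infinite is not conjugate into $\Diff_+^{1,\Lip}(S^1)$.

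\subsubsection{Origins of the method}
The hyperbolic metric of an interval, and the comparison of a diffeomorphism with a M\"obius map, are standard tools of one-dimensional dynamics \cite{MS}. The change of coordinates in Section~\ref{ss:inflate} is a variant of the one that Deroin, Kleptsyn and Navas use to make a group bi-Lipschitz \cite{DKN07}. We do not use property $(\star)$, nor any of the earlier partial answers. The analytic input consists of Lebesgue's differentiation theorems, Egorov's theorem and the Hardy--Littlewood maximal inequality.

\subsection{Outline of the proof of Theorem~\ref{thm:pseudo}}
Let $A$ be an invariant set, and take a tiny interval whose endpoints are density points of the complement of $A$. We spread this interval around by the generators, one at a time, merging intervals whenever they overlap. By minimality, an interval of definite length eventually appears. The Enlargement Lemma says that $A$ still has small measure in that interval. Parts (i) and (ii) follow at once.

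To keep track of density, we attach to each covered point a short interval, called a witness, in which $A$ has low density with respect to a family of weights. Merging does no harm to a witness, and neither does a M\"obius map. A generator degrades a witness slightly, and the accumulated degradation need not be bounded. However, if a step adds little of $A$ near a point, then a new witness for that point can be assembled from old ones. Averaging over all density levels, we find that the total loss is a small multiple of the measure of the covered part of $A$. That measure is in turn controlled by the witnesses, so the estimate closes.

For part (iii), we lengthen infinitely many orbits of gaps by a conjugation. The derivatives remain Lipschitz, and the new action violates the Enlargement Lemma.

\subsection{Outline of the paper}
Section~\ref{sec:back} fixes the setting and proves a distortion estimate. Witnesses are introduced in Section~\ref{sec:wit}. Section~\ref{sec:enl} proves the Enlargement Lemma, and Section~\ref{sec:main} deduces the results stated above.

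\section{Background from one-dimensional dynamics}\label{sec:back}
We write $|B|$ for the Lebesgue measure of $B\sse\bR$. All intervals are bounded and nondegenerate.

\subsection{Systems}
Only finitely many maps will be needed.

\begin{setting}\label{set:system}
A \emph{system} $(T,S,K)$ consists of the following data.
\begin{itemize}
\item A bounded open set $T\sse\bR$.
\item A finite set $S$ of maps $s\colon D_s\to\bR$, where $D_s$ is a compact interval and $s'$ is positive and Lipschitz. A set $B\sse\bR$ is \emph{invariant} if $y\in B\Leftrightarrow s(y)\in B$ for all $s\in S$ and $y\in D_s$.
\item Open sets $U_s\sse T$ such that $s(U_s)\sse T$ and $\overline{U_s}$ lies in the interior of $D_s$. A \emph{move} replaces a point $y\in U_s$ by $s(y)$.
\item A closed invariant set $K$ that meets $T$.
\end{itemize}
We require that whenever an open set $V$ meets $K\cap T$, each point of $K\cap T$ can be reached from a point of $V$ by finitely many moves.
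\end{setting}

\begin{lem}\label{lem:system}
Let $\HH$, $X$ and $K$ be as in Theorem~\ref{thm:pseudo}. There exist a compact set $T'\sse X$ and a system $(T,S,K\cap T')$ such that:
\begin{enumerate}
\item $T$ meets every orbit of $\HH$;
\item the interior of $T'$ contains $\overline T$ and all the sets $D_s$ and $s(D_s)$;
\item each $s\in S$ extends to an element of $\HH$ defined on a neighborhood of $D_s$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $T$ and the generators from the definition of compact generation, and add the inverses of the generators. Cover the domain of each generator by finitely many open subsets $U_s$, each relatively compact in the interior of a compact interval $D_s$ on which the extension is defined. Then two points of $T$ in the same orbit are joined by moves. The requirement in Setting~\ref{set:system} follows from the minimality of $K$. Any sufficiently large compact set $T'\sse X$ will do.
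\end{proof}

Until the end of Section~\ref{sec:enl} we fix a system, and a number $L\ge1$ with $1/L\le s'\le L$ for all $s\in S$. The letter $C$ and the notation $O(\cdot)$ refer to constants that depend only on the system.

Let $\theta\in(0,1)$. Each $s'$ is differentiable almost everywhere. By Egorov's theorem, there are a number $\delta_\theta\in(0,\theta]$ and measurable sets $E_s\sse D_s$ such that
\begin{equation}\label{eq:egorov}
|s'(y)-s'(z)-s''(z)(y-z)|\le\theta|y-z|
\end{equation}
whenever $z\in E_s$, $y\in D_s$ and $|y-z|\le\delta_\theta$, and such that
\begin{equation}\label{eq:Z}
Z:=\bigcup_{s\in S}s(D_s\setminus E_s)\qquad\text{satisfies}\qqu|Z|\le\theta.
\end{equation}
The value of $\theta$ will be chosen in Section~\ref{sec:enl}.

We will also use the following standard fact.

\begin{lem}\label{lem:cover}
Let $A\sse\bR$ be measurable, and let $\Omega$ be a union of intervals $I$ satisfying $|A\cap I|\le\lambda|I|$. Then $|A\cap\Omega|\le2\lambda|\Omega|$.
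\end{lem}

\begin{proof}
The union of the interiors differs from $\Omega$ by a countable set. Each compact subset of that union has a finite subcover of multiplicity at most two.
\end{proof}

\subsection{Distortion of the hyperbolic metric}
For an open interval $J=(a,b)$ and $y\in J$, put
\[
d_J(y)=\min(y-a,b-y),\qquad
\rho_J(y)=\frac1{y-a}+\frac1{b-y}=\frac{b-a}{(y-a)(b-y)}.
\]
The \emph{hyperbolic length} of an interval $I\sse J$ is $|I|_J=\int_I\rho_J$. We have
\begin{equation}\label{eq:hyp}
1/d_J\le\rho_J\le2/d_J,\qquad|(\log d_J)'|\le\rho_J,\qquad|(\log\rho_J)'|\le\rho_J.
\end{equation}
For a function $g$ on a compact interval $I\sse J$, we use the H\"older seminorm
\[
[g]_J=\sup\Big\{\frac{|g(y)-g(y')|}{\sqrt{|[y,y']|_J}}\ :\ y,y'\in I,\ y<y'\Big\}.
\]
If $J\sse D_s$, then the distortion of the hyperbolic metric by $s$ is measured by
\[
\psi(y)=\log\frac{\rho_{s(J)}(s(y))\,s'(y)}{\rho_J(y)}.
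\]

\begin{lem}\label{lem:dist}
Let $J\sse V\sse D_s$ be open intervals with $|V|\le\delta_\theta$. Let $I\sse J$ be a compact interval with $|I|_J\le1$, let $x\in I$, and put $d=d_V(x)$. The following hold for the restriction of $\psi$ to $I$.
\begin{enumerate}
\item Both $\sup|\psi|$ and $[\psi]_J$ are at most $Cd$.
\item If some $z\in E_s\cap V$ satisfies $|z-x|\le L^2d$, then both are at most $C\sqrt\theta\,d$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $J=(a,b)$, and let $M(u,v)$ be the mean of $s'$ over $[u,v]$. Then
\begin{equation}\label{eq:psi}
\psi(y)=\log\frac{s'(y)}{M(a,y)}+\log\frac{M(a,b)}{M(y,b)}.
\end{equation}
By \eqref{eq:hyp}, we have $d_J\le3d$ on $I$. In particular, $|I|\le 3d$.

(1) The function $M$ is Lipschitz in each variable. So $\psi$ is $C$--Lipschitz on $J$, and it tends to $0$ at both endpoints. Hence, for $y<y'$ in $I$,
\begin{equation}\label{eq:psilip}
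|\psi(y)|\le Cd,\qquad|\psi(y)-\psi(y')|\le Cd\,|[y,y']|_J.
\end{equation}
This gives the first assertion.

(2) Let $y\in I$. By symmetry we may assume $y-a\le b-y$, so that $y-a\le3d$. The points of $[a,y]$ lie within $Cd$ of $z$, and those of $J$ lie within $b-a+Cd$ of $z$. Put $\kappa=s''(z)/s'(z)$. From \eqref{eq:egorov} we get
\begin{align*}
s'(y)-M(a,y)&=s'(z)\big(\kappa(y-a)/2+O(\theta d)\big),\\
M(a,b)-M(y,b)&=\frac{y-a}{b-a}\big(M(a,y)-M(y,b)\big)\\
&=\frac{y-a}{b-a}\,s'(z)\big(-\kappa(b-a)/2+O(\theta(b-a+d))\big)\\
&=s'(z)\big(-\kappa(y-a)/2+O(\theta d)\big).
\end{align*}
Since $|V|\le\theta$, all these means are $s'(z)(1+O(\theta))$, and $d^2\le\theta d$. So the two terms of \eqref{eq:psi} are $\pm\kappa(y-a)/2+O(\theta d)$, with opposite signs. Thus $|\psi|\le C\theta d$ on $I$. The geometric mean of this bound and the second bound in \eqref{eq:psilip} gives $[\psi]_J\le C\sqrt\theta\,d$.
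\end{proof}

\section{Witnesses of low density}\label{sec:wit}
In this section, $A\sse\bR$ is an invariant measurable set. For $t\in[0,1]$, put
\[
\ell(t)=e^{t-4},\qquad\gamma(t)=2e^{1-t}.
\]
Note that $1/60<\ell(t)<1/20$ and $2\le\gamma(t)<6$.

\subsection{Definition and first properties}

\begin{defn}
Let $J$ be an open interval, let $t\in[0,1]$ and let $\lambda\ge0$. A compact interval $I=[u,x]\sse J$ is a \emph{$(t,\lambda)$--witness for $x$ in $J$} if $|I|_J\le\ell(t)$ and
\[
\int_I(1_A-\lambda)\,e^g\rho_J\le0\qquad\text{for all }g\colon I\to\bR\text{ with }[g]_J\le\gamma(t).
\]
For an open set $\UU$ and $x\in\UU$, we let $h_t(x,\UU)$ be the infimum of those $\lambda$ for which $x$ has a $(t,\lambda)$--witness in some open interval $J\sse\UU$.
\end{defn}

The parameter $t$ records how far a witness has degraded. A witness remains one if $t$ or $\lambda$ is increased. So $h_t(x,\UU)$ lies in $[0,1]$, and it is non-increasing in $t$ and in $\UU$.

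\begin{lem}\label{lem:wit}
If $I$ is a $(1,\lambda)$--witness for $x$ in $J$, then $|I|\le d_J(x)/10$ and $|A\cap I|\le\lambda|I|$.
\end{lem}

\begin{proof}
By \eqref{eq:hyp}, we have $|I|\le|I|_J\sup_Id_J\le e^{1/20}d_J(x)/20$. For the second assertion take $g=-\log\rho_J$, which satisfies $[g]_J\le1$.
\end{proof}

\subsection{Transporting a witness}
Let $W$ be an open interval and let $x\in W$. We put
\[
N_W(x)=[x-d_W(x)/2,\,x],
\]
and say that $x$ is \emph{bad in $W$} if $N_W(x)\sse Z$.

\begin{lem}\label{lem:transport}
There is a constant $C_1$, depending only on the system, with the following property. Let $V\sse D_s$ be an open interval with $|V|\le\delta_\theta$, and let $x\in W=s(V)$. Put
\[
\beta(x)=\begin{cases}C_1&\text{if $x$ is bad in $W$},\\ C_1\sqrt\theta&\text{otherwise},\end{cases}
\]
and $\eta=\beta(x)d_W(x)$. Then
\[
h_t(x,W)\le h_{t-\eta}(s^{-1}(x),V)\qquad\text{whenever }\eta\le t\le1.
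\]
\end{lem}

\begin{proof}
Let $I$ be a $(t-\eta,\lambda)$--witness for $x_0=s^{-1}(x)$ in some $J\sse V$. The numbers $d_V(x_0)$ and $d_W(x)$ agree up to a factor $L$. If $x$ is not bad, then $N_W(x)$ contains a point $s(z)$ with $z\in E_s\cap V$, and $|z-x_0|\le L^2d_V(x_0)$. For a suitable $C_1$, Lemma~\ref{lem:dist} therefore gives $\sup_I|\psi|\le\eta$ and $[\psi]_J\le\eta$ in both cases.

We check that $s(I)$ is a $(t,\lambda)$--witness in $s(J)$. First, $|s(I)|_{s(J)}\le e^\eta\ell(t-\eta)=\ell(t)$. Next, let $g$ be a function on $s(I)$ with $[g]_{s(J)}\le\gamma(t)$. Since $\gamma(t)\ge2$, we have
\[
[g\circ s+\psi]_J\le e^{\eta/2}\gamma(t)+\eta\le e^\eta\gamma(t)=\gamma(t-\eta).
\]
The invariance of $A$ now yields
\[
\int_{s(I)}(1_A-\lambda)\,e^g\rho_{s(J)}=\int_I(1_A-\lambda)\,e^{g\circ s+\psi}\rho_J\le0.\qedhere
\]
\end{proof}

\subsection{Renewing a witness}
The next lemma assembles a witness with $t=0$ from smaller ones with $t=1$. The price is the density of the part of $A$ that the smaller ones miss.

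\begin{lem}\label{lem:renew}
Let $\UU$ be a finite, possibly empty, union of open intervals. Let $\lambda\ge0$ be such that $h_1(y,\UU)\le\lambda$ for all $y\in\UU$. Let $W$ be an open interval, let $x\in W\setminus\UU$, and put
\[
d=d_W(x),\qquad m=\big|(A\setminus\UU)\cap[x-d/200,\,x]\big|.
\]
Then $h_0(x,W)\le\lambda+800\,m/d$.
\end{lem}

\begin{proof}
After an arbitrarily small increase of $\lambda$, each $y\in\UU$ has a $(1,\lambda)$--witness in some interval $J\sse\UU$. Put $r=d/400$ and $Q=[x-2r,x]$. On $Q$ we have $\rho_W\le2.02/d$, so that $|Q|_W\le0.0101<\ell(0)$.

Let us call $w=e^g\rho_W$ a \emph{weight} if $g$ is a function on $Q$ with $[g]_W\le\gamma(0)$. The oscillation of $\log w$ is at most $6\sqrt{0.0101}+0.0101<\log2$. Hence
\begin{equation}\label{eq:weight}
\max w\le2\min w.
\end{equation}

\setcounter{claim}{0}
\begin{claim}\label{cl:one}
Each $y\in\UU\cap[x-r,x]$ is the right endpoint of a compact interval $I\sse\UU\cap Q$ such that $\int_I(1_A-\lambda)w\le0$ for all weights $w$.
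\end{claim}

Let $I$ be a $(1,\lambda)$--witness for $y$ in $J\sse\UU$. As $x\notin J$, we have $d_J(y)\le r$, and Lemma~\ref{lem:wit} gives $I\sse Q$. On $I$ we then have $d_J\le2r$, so that $\rho_W\le\rho_J/99$. Write $w=e^{\tilde g}\rho_J$ on $I$, where $\tilde g=g+\log\rho_W-\log\rho_J$. By \eqref{eq:hyp},
\[
[\tilde g]_J\le6/\sqrt{99}+2/\sqrt{20}<\gamma(1).
\]
This proves the claim.

\begin{claim}\label{cl:two}
There exists $u\in[x-2r,x-r]$ such that $\int_{[u,x]\cap\UU}(1_A-\lambda)w\le0$ for all weights $w$.
\end{claim}

Let $(p,q)$ be a component of $\UU$ that meets $[x-r,x]$. Note that $q\le x$. Put $p_1=\max(p,x-r)$ and $p_2=\max(p,x-2r)$. For $y\in(p_1,q)$, let $v_y$ be the least $v\in[p_2,y]$ such that $\int_v^y(1_A-\lambda)w\le0$ for all weights. Then $v_y\le p_1$, for otherwise Claim~\ref{cl:one} applied at $v_y$ would produce a smaller value. Letting $y\to q$ along a suitable sequence, we obtain $v\in[p_2,p_1]$ such that $\int_v^q(1_A-\lambda)w\le0$ for all weights.

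If $p\ge x-r$, then $v=p$. At most one component contains $x-r$. We let $u$ be its value of $v$ if there is such a component, and we let $u=x-r$ otherwise. The claim follows by summing over the components.

Now let $I=[u,x]$, so that $|I|\ge r$. By Claim~\ref{cl:two} and \eqref{eq:weight}, every weight satisfies
\[
\int_I(1_A-\lambda)w\le\int_{I\cap(A\setminus\UU)}w\le\frac{2m}r\int_Iw.
\]
A function $g$ on $I$ extends to $Q$, as a constant to the left of $u$, with the same seminorm. So $I$ is a $(0,\lambda+2m/r)$--witness for $x$ in $W$.
\end{proof}

\section{The Enlargement Lemma}\label{sec:enl}
We say that an interval $(a,b)$ is \emph{$\epsilon$--sparse} for a set $A$ if
\[
|A\cap(a,a+r)|\le\epsilon r\quad\text{and}\quad|A\cap(b-r,b)|\le\epsilon r\qquad\text{for all }0<r\le b-a.
\]

\begin{lem}[Enlargement Lemma]\label{lem:enl}
For each system $(T,S,K)$ there is a constant $C$ such that the following holds for all sufficiently small $\delta>0$. Let $A$ be an invariant measurable set, and let $\epsilon>0$. Suppose that $V_0\sse T$ is an open interval such that:
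\begin{enumerate}[(i)]
\item $|V_0|<\delta$;
\item $V_0$ meets $K$, and both of its endpoints lie in $K$;
\item $V_0$ is $\epsilon$--sparse for $A$.
\end{enumerate}
Then some interval $V$ of length $\delta$ meets $T$ and satisfies $|A\cap V|\le C\epsilon$.
\end{lem}

The point is that $\delta$ and $C$ depend neither on $\epsilon$ nor on the length of $V_0$.

We fix $p\in K\cap T$. We take $\delta\le\delta_\theta$ so small that $[p-\delta,p+\delta]\sse T$, and that $D_s$ contains the closed $\delta$--neighborhood of $U_s$ for each $s\in S$.

\subsection{Spreading an interval}
We define finite unions of open intervals
\[
V_0=\UU_0\sse\UU_1\sse\UU_2\sse\cdots.
\]
In the $n$-th \emph{step}, we choose $s\in S$ and a component $V$ of $\UU_{n-1}$ that meets $U_s$, and we put
\[
W_n=s(V),\qquad\UU_n=\UU_{n-1}\cup W_n.
\]
We stop as soon as some component has length at least $\delta$. So the interval $V$ used in a step has length less than $\delta$, and its closure lies in $D_s$.

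The steps are made in rounds. At the start of a round, we list all pairs $(s,V)$ such that $V$ is a component meeting $U_s$. For each pair in turn, we make the step given by $s$ and the current component containing $V$.

By induction, each component of $\UU_n$ meets $T$ and has its endpoints in $K$. Moreover, $\UU_n$ lies within distance $L\delta$ of $T$, so that $|\UU_n|\le C$.

\begin{lem}\label{lem:stop}
Some $\UU_n$ has a component of length at least $\delta$.
\end{lem}

\begin{proof}
Otherwise $\bigcup_n\UU_n$ is closed under moves, and so it contains $K\cap T$. By compactness, some $\UU_n$ contains $K\cap[p-\delta,p+\delta]$. The component of $\UU_n$ containing $p$ is shorter than $\delta$, so its endpoints belong to $K\cap[p-\delta,p+\delta]$. They do not belong to $\UU_n$, which is a contradiction.
\end{proof}

\subsection{Averaging over levels}
For $t\in[0,1]$, define
\[
\lambda_n(t)=\max_{k\le n}\ \sup_{x\in\UU_k}h_t(x,\UU_k),\qquad\Phi_n=\int_0^1\lambda_n(t)\,dt.
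\]
The function $\lambda_n(t)$ is non-increasing in $t$ and non-decreasing in $n$. In particular, $\lambda_n(1)\le\Phi_n$.

Let $\Omega_n$ be the union of the intervals $N_{W_k}(x)$, taken over all $1\le k\le n$ and all $x$ that are bad in $W_k$. Note that $\Omega_n\sse Z$. We denote the part of $A$ that is first covered in step $n$ by
\[
A_n=A\cap(\UU_n\setminus\UU_{n-1}).
\]

\begin{lem}\label{lem:step}
We have $\Phi_n-\Phi_{n-1}\le C\sqrt\theta\,|A_n|+C|A_n\cap\Omega_n|$.
\end{lem}

\begin{proof}
Write $W=W_n=s(V)$, and call the points of $W\setminus\UU_{n-1}$ \emph{new}. For a new point $x$, let $\beta(x)$ be as in Lemma~\ref{lem:transport}, and put
\[
d(x)=d_W(x),\qquad m(x)=\big|A_n\cap[x-d(x)/200,\,x]\big|.
\]
For a level $\lambda\ge0$, we let
\[
\sigma_n(\lambda)=\sup\{t\in[0,1]:\lambda_n(t)>\lambda\},
\]
where $\sup\varnothing=0$. By Fubini's theorem, $\Phi_n=\int_0^\infty\sigma_n(\lambda)\,d\lambda$. Put $\lambda_*=\lambda_{n-1}(1)$. If $\lambda<\lambda_*$, then $\sigma_n(\lambda)=\sigma_{n-1}(\lambda)=1$.

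\begin{claim*}
If $\lambda>\lambda_*$, then $\sigma_n(\lambda)\le\sigma_{n-1}(\lambda)+c(\lambda)$, where
\[
c(\lambda)=\sup\big\{\beta(x)d(x)\ :\ x\text{ is new and }800\,m(x)/d(x)>\lambda-\lambda_*\big\}.
\]
\end{claim*}

Suppose that $t>\sigma_{n-1}(\lambda)$ and $\lambda_n(t)>\lambda$. Since $\lambda_{n-1}(t)\le\lambda$, some new point $x$ satisfies $h_t(x,\UU_n)>\lambda$. Hence $h_t(x,W)>\lambda$. Applying Lemma~\ref{lem:renew} to $\UU_{n-1}$, we find
\[
\lambda<h_0(x,W)\le\lambda_*+800\,m(x)/d(x).
\]
So $\beta(x)d(x)\le c(\lambda)$. Put $t'=t-\beta(x)d(x)$. If we had $t'>\sigma_{n-1}(\lambda)$, then Lemma~\ref{lem:transport} would give
\[
h_t(x,W)\le h_{t'}(s^{-1}(x),V)=h_{t'}(s^{-1}(x),\UU_{n-1})\le\lambda_{n-1}(t')\le\lambda,
\]
which is false. Thus $t'\le\sigma_{n-1}(\lambda)$, and the claim is proved.

It remains to integrate $c(\lambda)$. For $j\in\bZ$, we divide the new points satisfying $2^{-j}\le d(x)<2^{1-j}$ into two classes, according to whether they are bad in $W$. The function $\beta$ is constant on each class $P$. The contribution of $P$ to $c(\lambda)$ is at most $2^{1-j}\beta$, and it vanishes unless $\lambda-\lambda_*<800\cdot2^j\sup_Pm$. Therefore
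\[
\Phi_n-\Phi_{n-1}\le\int_{\lambda_*}^\infty c(\lambda)\,d\lambda\le1600\sum_P\beta|_P\cdot\sup_Pm.
\]
For $x$ in a class of index $j$, the interval $[x-d(x)/200,x]$ lies in
\[
R_j=\{y\in W:2^{-j-1}\le d_W(y)\le2^{2-j}\}.
\]
It also lies in $\Omega_n$ if $x$ is bad. So the last sum is at most
\[
C_1\sum_j\big(\sqrt\theta\,|A_n\cap R_j|+|A_n\cap\Omega_n\cap R_j|\big).
\]
No point belongs to more than four of the sets $R_j$, and the lemma follows.
\end{proof}

\subsection{Closing the estimate}

\begin{lem}\label{lem:mass}
We have $|A\cap\UU_n|\le C\Phi_n$ and $|A\cap\Omega_n|\le C\theta\,\Phi_n$.
\end{lem}

\begin{proof}
Let $\lambda>\lambda_n(1)$. The set $\UU_n$ is a union of $(1,\lambda)$--witnesses. Lemmas~\ref{lem:cover} and~\ref{lem:wit} give $|A\cap\UU_n|\le2\lambda|\UU_n|$.

Now let $N=N_{W_k}(x)$ be one of the intervals forming $\Omega_n$. Write $W_k=s(V)$ and $d=d_{W_k}(x)$. The interval $s^{-1}(N)$ has length at most $Ld/2$, and $d_V\le2Ld$ on it. Each of its points has a $(1,\lambda)$--witness in a subinterval of $V$, and this witness has length at most $Ld/5$. The same two lemmas give $|A\cap s^{-1}(N)|\le2\lambda Ld$. By invariance,
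\[
|A\cap N|\le2L^2\lambda d=4L^2\lambda|N|.
\]
Lemma~\ref{lem:cover} and \eqref{eq:Z} now imply $|A\cap\Omega_n|\le8L^2\lambda\theta$. Finally, we let $\lambda$ decrease to $\lambda_n(1)$, which is at most $\Phi_n$.
\end{proof}

\begin{proof}[Proof of the Enlargement Lemma]
The sets $A_k$ are disjoint, and the sets $\Omega_k$ increase. Summing Lemma~\ref{lem:step} and applying Lemma~\ref{lem:mass}, we obtain
\[
\Phi_n\le\Phi_0+C\sqrt\theta\,|A\cap\UU_n|+C|A\cap\Omega_n|\le\Phi_0+C_2\sqrt\theta\,\Phi_n,
\]
where $C_2$ depends only on the system. We now fix $\theta$ so that $C_2\sqrt\theta\le1/2$. This choice, and the resulting bound on $\delta$, depend only on the system. As $\Phi_n$ is finite, we get $\Phi_n\le2\Phi_0$.

Let $x\in V_0$ and $d=d_{V_0}(x)$. Sparseness at the nearer endpoint gives $|A\cap[x-d/200,x]|\le2\epsilon d$. Lemma~\ref{lem:renew}, applied with $\UU=\varnothing$ and $\lambda=0$, shows that $h_0(x,V_0)\le1600\epsilon$. So $\Phi_0\le1600\epsilon$, and Lemma~\ref{lem:mass} gives $|A\cap\UU_n|\le C\epsilon$ for every $n$ up to and including the last step.

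By Lemma~\ref{lem:stop}, the last set $\UU_n$ has a component of length at least $\delta$. This component meets $T$, and so it contains the required interval.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}
Let $\HH$, $X$ and $K$ be as in Theorem~\ref{thm:pseudo}, and let $(T,S,K\cap T')$ be the system from Lemma~\ref{lem:system}. Every $\HH$--invariant set is invariant for this system.

\subsection{Ergodicity and zero measure}

\begin{proof}[Proof of Theorem~\ref{thm:pseudo}, parts (i) and (ii)]
Let $B\sse K$ be an $\HH$--invariant set of positive measure, and put $A=\bR\setminus B$. Since $T$ meets every orbit, countably many images of open subsets of $T$ cover $X$. So $|B\cap T|>0$. Fix $\delta$ as in the Enlargement Lemma, so small that $T'$ contains the closed $\delta$--neighborhood of $T$.

Let $\epsilon\in(0,1)$. By the Lebesgue density theorem, there exists $r_0>0$ such that
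\[
\{x\in B\cap T\ :\ |A\cap(x-r,x+r)|\le\epsilon r\text{ for all }r\le r_0\}
\]
has positive measure. Choose points $a<b$ of this set in one component of $T$, with $b-a<\min(r_0,\delta)$. The interval $(a,b)$ is $\epsilon$--sparse for $A$, and in particular it meets $K$. The Enlargement Lemma gives an interval $V_\epsilon\sse T'$ of length $\delta$ such that $|A\cap V_\epsilon|\le C\epsilon$.

Letting $\epsilon\to0$ along a suitable sequence, we obtain an open interval $V\sse T'$ in which $B$ has full measure. As $K$ is closed in $X$, it contains $V$. Taking $B=K$, we obtain part (ii). If $K=X$, then $V$ meets every orbit, and so $B$ is conull. This is part (i).
\end{proof}

\subsection{The Inflation Trick}\label{ss:inflate}
The following operation preserves the class of Lipschitz derivatives, but not in general the class $C^2$. So the Lipschitz case of the Enlargement Lemma is needed even for smooth groups.

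\begin{lem}[Inflation Trick]\label{lem:inflate}
Consider a system, and a locally integrable function $f\colon\bR\to[1,\infty)$ such that $f\circ s=f$ on $D_s$ for each $s\in S$. Put $F(x)=\int_0^xf$. Then the conjugate of the system by the homeomorphism $F$ is again a system.
\end{lem}

\begin{proof}
Only the regularity needs to be checked. For $u,v\in D_s$, we have
\[
F(s(v))-F(s(u))=\int_u^vs'f=\int_{F(u)}^{F(v)}s'\circ F^{-1}.
\]
So $FsF^{-1}$ has derivative $s'\circ F^{-1}$. This is Lipschitz, since $F^{-1}$ is.
\end{proof}

\subsection{Orbits of gaps}

\begin{proof}[Proof of Theorem~\ref{thm:pseudo}, part (iii)]
Assume the contrary. After reflecting $\bR$ if necessary, we find distinct orbits $O_1,O_2,\ldots$ consisting of points of $K$ that are isolated from the right. For such a point $z$, let $I_z$ be the gap with left endpoint $z$; by a gap we mean a component of $X\setminus K$. Put
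\[
B_n=\bigcup\{I_z:z\in O_n\cap T'\}.
\]
These sets are nonempty and disjoint. As $T'$ is bounded, the length of the longest gap in $B_n$ tends to zero.

A sufficiently short gap that meets $D_s$ is carried by the extension of $s$ to a gap in $T'$, and left endpoints correspond. The same is true for $s(D_s)$ and $s^{-1}$. After discarding finitely many indices, we may therefore assume that each $B_n$ is a bounded invariant set of the system, and that its gaps have both endpoints in $K$. Let $\nu_n$ be the normalized Lebesgue measure on $B_n$.

\begin{claim*}
There exist a point $p\in T$, open intervals $Q_j$ centered at $p$, and pairwise distinct indices $m_1,n_1,m_2,n_2,\ldots$ such that
\[
\nu_n(Q_j)>4^j|Q_j|\qquad\text{for }n\in\{m_j,n_j\}.
\]
\end{claim*}

Passing to a subsequence, we may assume that $\nu_n$ converges weakly to a probability measure $\nu$. This measure is supported on $K\cap T'$. Some element of $\HH$ maps a compact neighborhood of a point in the support of $\nu$ into a compact set $T_0\sse T$. For large $n$, it maps the part of $B_n$ in that neighborhood into $B_n\cap T_0$, and its derivative is bounded below. Hence $\nu(T_0)\ge\limsup\nu_n(T_0)>0$.

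By part (ii), the measure $\nu$ is singular. So its symmetric derivative is infinite at $\nu$--almost every point, and in particular at some $p\in T$. Choose $Q_j$ with $\nu(Q_j)>4^j|Q_j|$. The same inequality then holds for $\nu_n$ for all large $n$, and the claim follows.

Note that $|Q_j|<4^{-j}$. For each $j$ and each $n\in\{m_j,n_j\}$, we put
\[
f=\frac{2^j|Q_j|}{|B_n\cap Q_j|}\quad\text{on }B_n.
\]
We put $f=1$ elsewhere. Then $f\ge1$, and for such $n$ we have
\begin{equation}\label{eq:inflate}
\int_{B_n\cap Q_j}f=2^j|Q_j|,\qquad\int_{B_n}f=\frac{2^j|Q_j|}{\nu_n(Q_j)}<2^{-j}.
\end{equation}
So the Inflation Trick applies. Let $\delta$ and $C$ be given by the Enlargement Lemma for the system conjugated by $F$. For a large $j_0$, put
\[
B=\bigcup_{j\ge j_0}(B_{m_j}\cup B_{n_j}),\qquad A=\bR\setminus F(B).
\]
By \eqref{eq:inflate}, we may fix $j_0$ so that $|F(B)|<\delta/2$. The set $A$ is invariant for the conjugated system, and
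\begin{equation}\label{eq:thick}
|A\cap V|>\delta/2\qquad\text{for every interval $V$ of length }\delta.
\end{equation}

Outside $B$, the function $f$ is bounded by some constant $\Lambda$. So the set $A_j^*=A\cap F(Q_j)$ has measure at most $\Lambda|Q_j|$. Put $\epsilon=\delta/(2C)$. The uncentered maximal function of $1_{A_j^*}$ exceeds $\epsilon$ on a set of measure at most $2\Lambda|Q_j|/\epsilon$. If $2^j>2\Lambda/\epsilon$, then \eqref{eq:inflate} shows that each of the sets
\[
F(B_{m_j}\cap Q_j),\qquad F(B_{n_j}\cap Q_j)
\]
contains a point at which this maximal function is at most $\epsilon$. Call these points $y<y'$. The interval $(y,y')$ lies in $F(Q_j)$, and hence is $\epsilon$--sparse for $A$.

The points $y$ and $y'$ lie in distinct gaps of $F(K)$, and these gaps are disjoint from $A$ when $j\ge j_0$. Let $a$ be the left endpoint of the first gap, and let $b$ be the right endpoint of the second. Then $(a,b)$ is still $\epsilon$--sparse, it meets $F(K)$, and its endpoints lie in $F(K)$. By \eqref{eq:inflate}, it shrinks to $F(p)\in F(T)$ as $j\to\infty$. So the Enlargement Lemma applies for large $j$. It gives an interval $V$ of length $\delta$ with $|A\cap V|\le C\epsilon=\delta/2$, which contradicts \eqref{eq:thick}.
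\end{proof}

\subsection{Groups and foliations}

\begin{proof}[Proof of the Main Theorem]
Let $\HH$ be the pseudogroup on $\bR$ generated by all lifts of the elements of $G$. Its restriction to $T=(0,2)$ is generated by the restrictions of the unit translation and of finitely many lifts of the generators of $G$. So $\HH$ is compactly generated. Minimal sets of $G$ lift to minimal sets of $\HH$, and a gap is determined by its left endpoint. We conclude by Theorem~\ref{thm:pseudo}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fol}]
The preimage of a minimal set in the transverse orientation cover is a union of at most two minimal sets, and the conclusions descend from that cover. So we may assume that $\FF$ is transversely oriented. We realize a complete transversal as an open set $X\sse\bR$. The holonomy pseudogroup is compactly generated, since $Y$ is compact \cite{Ha}. Leaves correspond to orbits, and a saturated measurable set has zero volume exactly when its trace on $X$ is null. Theorem~\ref{thm:pseudo} now gives the assertions about volume and border leaves. Finally, each component of the complement of an exceptional minimal set is adjacent to a border leaf, and a leaf has only two sides.
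\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Corollary~\ref{cor:crit}]
By the Main Theorem, (1) implies (2) and (3). For the converses, let $\tau\in(0,1)$. We use Denjoy's classical construction (cf.\ \cite{He}) to find a $C^{1+\tau}$ diffeomorphism for which both (2) and (3) fail.

Let $R$ be an irrational rotation, and let $p_1,p_2,\ldots$ lie in distinct orbits. For a large constant $N$, insert at $R^n(p_j)$ an interval $I_{j,n}$ of length
\[
l_{j,n}=(|n|+2^jN)^{-1/\tau}.
\]
These lengths have a finite sum. We retain the Lebesgue measure on the rest of the circle. Fix a smooth function $\chi$ supported in $(0,1)$ with integral one. Map $I_{j,n}$ onto $I_{j,n+1}$ with derivative $1+(l_{j,n+1}/l_{j,n}-1)\chi$, where $\chi$ is rescaled affinely to $I_{j,n}$.

Together with $R$, these maps define a homeomorphism of the enlarged circle. It is a primitive of the function given by the formula above on each $I_{j,n}$, and by $1$ elsewhere. The quantity $|l_{j,n+1}/l_{j,n}-1|$ is bounded by a fixed multiple of $l_{j,n}^\tau$. So this function is H\"older with exponent $\tau$, and it is positive if $N$ is large. The complement of the interiors of the $I_{j,n}$ is an exceptional minimal set. It has positive measure and infinitely many orbits of gaps.
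\end{proof}

\section{Further questions}
Denjoy's theorem only needs the derivative to have bounded variation, while Lemma~\ref{lem:dist} uses a Lipschitz bound. Moreover, Corollary~\ref{cor:crit} does not address ergodicity.

\begin{que}
\begin{enumerate}
\item Does the Main Theorem hold for $C^1$ diffeomorphisms whose derivatives have bounded variation?
\item For which $\alpha\in(1,2)$ is every minimal finitely generated subgroup of $\Diff_+^\alpha(S^1)$ ergodic?
\end{enumerate}
\end{que}

Our proof does not analyze non-expandable points, and so it leaves open the following structural question from \cite{DKN09}.

\begin{que}
Let $G\le\Diff_+^2(S^1)$ be a finitely generated group with no invariant probability measure. Must $G$ have property $(\star)$? That is, is each non-expandable point of the minimal set a right-isolated fixed point of some element of $G$, and a left-isolated fixed point of some element of $G$?
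\end{que}

\end{document}
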